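\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\di}{\operatorname{div}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Harnack inequality for anisotropic diffusion]{Gradient estimates and the exact range of the Harnack inequality for $u_t=\sum_i\partial_i(|\partial_iu|^{p_i-2}\partial_iu)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all exponents $1<p_1\le\dots\le p_n$ for which non-negative solutions of the anisotropic diffusion equation
$$u_t=\sum_{i=1}^n\partial_i\big(|\partial_iu|^{p_i-2}\partial_iu\big)$$
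satisfy the intrinsic Harnack inequality. The necessary and sufficient condition is $\max\{2,p_n\}<\frac{n+1}{n}\bar p$, where $\bar p$ is the harmonic mean of the exponents. Sufficiency covers fast diffusion and the mixed case $p_1<2<p_n$. Necessity, endpoint included, answers a question of Ciani, Mosconi and Vespri in the negative. Both proofs start from a gradient bound obtained by adapting the Nash--Moser scheme of He, Ma and Wang. As applications we obtain a Cheng--Yau type gradient estimate and a Liouville theorem, each in its exact range.
\end{abstract}

\maketitle
\leftline{\quad Key words: Harnack inequality; gradient estimate; Nash--Moser iteration}
\leftline{\quad MSC 2020: 35K92; 35B45; 35B53}

\section{Introduction}

A basic question about a diffusion equation is whether one value of a non-negative solution controls the solution nearby. Harnack inequalities and logarithmic gradient estimates are the two classical forms of such control, and scale invariant versions of them lead to Liouville theorems.

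The model results are the Cheng--Yau estimate \cite{CY} for positive harmonic functions and Moser's parabolic Harnack inequality \cite{Mo}. For $u_t=\Delta_pu$, the cylinders in the Harnack inequality must depend on the value of the solution. This \emph{intrinsic} inequality was proved by DiBenedetto \cite{DB} for $p>2$ and by DiBenedetto and Kwong \cite{DK} for $\frac{2n}{n+1}<p<2$. It fails for $p\le\frac{2n}{n+1}$; see \cite{DGV}.

This paper deals with the equation
\begin{equation}\label{eq}
u_t=\sum_{i=1}^n\partial_i\big(|\partial_iu|^{p_i-2}\partial_iu\big),\qquad 1<p_1\le\dots\le p_n<\infty,
\end{equation}
in open subsets of $\R^{n+1}$, $n\ge2$. It appears already in the book of Lions \cite{Li}. Diffusion is slow in the directions with $p_i>2$ and fast in those with $p_i<2$. Even stationary weak solutions can be unbounded \cite{Gi,Ma}, and we always work with locally bounded ones (Definition \ref{def}). Put
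$$\Theta=\sum_{i=1}^n\frac1{p_i},\qquad \bar p=\frac n\Theta,\qquad q=\max\{2,p_n\}.$$

Let us review what is known. Ciani, Mosconi and Vespri \cite{CMV} constructed a Barenblatt solution of \eqref{eq} and used it to prove the intrinsic Harnack inequality when
\begin{equation}\label{cmv}
2<p_1\le\dots\le p_n<\frac{n+1}{n}\bar p,\qquad \bar p<n.
\end{equation}
They asked whether it remains true for
\begin{equation}\label{question}
\frac{n+1}{n}\bar p\le p_n<\frac{n+2}{n}\bar p,
\end{equation}
where weak solutions are still locally bounded. Liouville theorems for slow diffusion were deduced by Ciani and Guarnotta \cite{CG}. When every $p_i<2$, Feo, V\'azquez and Volzone \cite{FVV} studied self-similar solutions and large time behaviour, and Ciani, Henriques and Skrypnik \cite{CHS} proved Harnack estimates of integral type. For the related anisotropic Trudinger equation see \cite{CGS}. We know of no earlier pointwise Harnack inequality for \eqref{eq} with general fast or mixed exponents.

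More is known about stationary solutions. Bounded ones are locally Lipschitz if $p_1\ge2$, by Bousquet and Brasco \cite{BB}, and if $p_n\le2$, by Bousquet, Brasco and Leone \cite{BBL}. A parabolic version for equal exponents $p_i\ge2$ is in \cite{BBLV}. Ciani, Skrypnik and Vespri \cite{CSV} proved an elliptic Harnack estimate when the exponents take the two values $2$ and $p<2$. Recently Byun and Kim \cite{BK} showed that, for $p_1\ge2$ and $\bar p<n$, the threshold for the elliptic Harnack inequality is $p_n=\frac{(n-1)\bar p}{n-\bar p}$.

We show that the parabolic inequality holds exactly when
\begin{equation}\label{range}
\max\{2,p_n\}<\frac{n+1}{n}\bar p,\qquad\text{that is,}\qquad q\Theta<n+1.
\end{equation}
For $k,\tau>0$ define the intrinsic boxes and cylinders
$$K(k,\tau)=\{x\in\R^n:\ |x_i|^{p_i}<\tau k^{p_i-2}\text{ for all }i\},\qquad Q(k,\tau)=K(k,\tau)\times(-\tau,\tau).$$
Here is the main result.

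\begin{thm}\label{thm1}
Assume \eqref{range}. There is $C>1$, depending only on $n$ and the $p_i$, with the following property. Let $k,\tau>0$ and $z_0=(x_0,t_0)$, and let $u\ge0$ solve \eqref{eq} in $z_0+Q(k,C\tau)$. Then for all $x\in x_0+K(k,\tau/C)$ and $s\in[\tau/2,2\tau]$:
\begin{enumerate}
\item[(a)] if $u(z_0)\ge k$, then $u(x,t_0+s)\ge k/C$;
\item[(b)] if $u(z_0)\le k$, then $u(x,t_0-s)\le Ck$.
\end{enumerate}
In particular, if $k=u(z_0)$, then
\begin{equation}\label{harnack}
C^{-1}u(x,t_0-s)\le u(x_0,t_0)\le C\,u(x,t_0+s).
\end{equation}
\end{thm}

\begin{rem}
For equal exponents, \eqref{range} is the classical condition $p>\frac{2n}{n+1}$. Compared with \eqref{cmv}, the assumptions $p_1>2$ and $\bar p<n$ are removed. For instance, if $n=2$ and $p_2\ge2$, the condition is $p_2<2p_1$, which allows the mixed pair $(3/2,5/2)$.
\end{rem}

If all directions are fast, the waiting time disappears and we obtain an estimate of Cheng--Yau type.

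\begin{thm}\label{thm2}
Assume $p_n<2$ and $\bar p>\frac{2n}{n+1}$. There is $C>1$, depending only on $n$ and the $p_i$, such that every solution $u\ge0$ in $P=\prod_i(-R_i,R_i)\times(-T,T)$ satisfies
\begin{equation}\label{cy}
\sum_{i=1}^n|\partial_iu|^{p_i}\le C\Big(\frac{u^2}{T}+\sum_{i=1}^n\frac{u^{p_i}}{R_i^{p_i}}\Big)\qquad\text{a.e. in }\tfrac12P.
\end{equation}
Moreover, if $k=u(z_0)>0$ and $z_0+Q(k,C\tau)\subset P$, then $k/C\le u\le Ck$ in $z_0+Q(k,\tau/C)$.
\end{thm}

Outside the range \eqref{range} there are global solutions whose positivity does not spread.

\begin{thm}\label{thm3}
Assume that \eqref{range} fails. For every $\delta\in(0,1)$ there is a solution $u\ge0$ of \eqref{eq} in $\R^{n+1}$ such that $u(0,0)=1$ and
$$u\le\delta\ \text{ on }\{x_n\ge1\}\quad\text{if }p_n\ge2,\qquad\quad u\le\delta\ \text{ on }\{t\ge1\}\quad\text{if }p_n<2.$$
\end{thm}

\begin{rem}
For these solutions $\tau$ may be taken arbitrarily large. Hence the second inequality in \eqref{harnack} fails, whatever constants are placed in the size of the box and in the waiting time. This answers the question of \cite{CMV} negatively throughout \eqref{question}. The failure is not inherited from stationary solutions. For example, the exponents $(3,3,3,3,4)$ satisfy \eqref{question}, while the elliptic threshold of \cite{BK} equals $48/7>4$.
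\end{rem}

\begin{cor}\label{cor}
All non-negative solutions of \eqref{eq} in $\R^{n+1}$ are constant if and only if $p_n<2$ and $\bar p>\frac{2n}{n+1}$. These are also exactly the exponents for which \eqref{cy} holds.
\end{cor}

Our starting point is the method of He, Ma and Wang \cite{HMW} for $\Delta_pv+bv^q+cv^r=0$, which builds on Wang and Zhang \cite{WZ}. One combines a Bochner formula for the linearized operator with a high power of the gradient, absorbs the cut-off errors to get a universal $L^\beta$ bound, and then iterates. For \eqref{eq} the linearized operator may degenerate in some directions and blow up in others. We therefore keep only the derivative along the flux, and a convexity inequality takes the place of the Sobolev inequality. The gain of integrability from the boundedness of $u$ is a known device; see \cite{BB}.

The passage from expansion of positivity to the Harnack inequality follows the selection scheme of \cite{DB,CMV}. We obtain the expansion without a Barenblatt solution. Instead we combine Aleksandrov reflection, used for \eqref{eq} in \cite{FVV}, with a doubling argument in the spirit of \cite{PQS} and the balance of mass.

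The paper is arranged as follows. Section 2 contains the scaling and an approximation lemma. In Section 3 we derive the gradient bound and prove Theorems \ref{thm1} and \ref{thm2}. Theorem \ref{thm3} and Corollary \ref{cor} are proved in Section 4.

\section{Preliminary}

The symbols $\nabla$ and $\di$ refer to the space variables. We write $K_r=(-r,r)^n$, $Q_r=(-r,r)^{n+1}$ and
$$F(\xi)=\sum_i|\xi_i|^{p_i}/p_i,\qquad\A=\nabla F.$$
Unless stated otherwise, $c$ and $C$ are positive constants depending only on $n$ and the $p_i$.

\begin{defn}\label{def}
A \emph{solution} of \eqref{eq} in an open set $\Omega\subset\R^{n+1}$ is a function $u\in L^\infty_{loc}(\Omega)$ such that $\partial_iu\in L^{p_i}_{loc}(\Omega)$ for all $i$ and $u_t=\di\A(\nabla u)$ in distributions.
\end{defn}

Pointwise values refer to the continuous representative given by Proposition \ref{reg}.

Let $D_{k,\tau}$ be the positive diagonal linear map that takes $Q_1$ onto $Q(k,\tau)$. Then $D_{k,\tau}D_{k',\tau'}=D_{kk',\tau\tau'}$. If $u$ is a solution, so is
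\begin{equation}\label{scale}
z\longmapsto k^{-1}u(z_0+D_{k,\tau}z).
\end{equation}
We also use a second parametrization of the same sets:
$$K[k,R]=K(k,Rk^{2-q}),\qquad Q[k,R]=Q(k,Rk^{2-q}).$$
The half-sides of $Q[k,R]$ are $(Rk^{p_i-q})^{1/p_i}$ in space and $Rk^{2-q}$ in time. So $Q[k,R]$ increases with $R$ and is non-increasing in $k$. Condition \eqref{range} enters only through the identity
\begin{equation}\label{mass}
k\,\big|K[k,R]\big|=2^nR^{\Theta}k^{\,n+1-q\Theta}.
\end{equation}

Next we regularize the equation. For $0<\eps\le1$ define even functions $\phi_i$ by
$$\phi_i(0)=\phi_i'(0)=0,\qquad \phi_i''(s)=(p_i-1)\Big(\frac{\eps+s^2}{1+\eps s^2}\Big)^{(p_i-2)/2},$$
and put $F_\eps(\xi)=\sum_i\phi_i(\xi_i)$ and $\A_\eps=\nabla F_\eps$. For fixed $\eps$, each $\phi_i''$ lies between two positive constants. As $\eps\to0$, $\phi_i'(s)\to|s|^{p_i-2}s$ locally uniformly. Hence $F_\eps\to F$ locally uniformly, and the same holds for the Legendre transforms $F_\eps^*\to F^*$.

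The quotient $s\phi_i'''/\phi_i''$ lies between $0$ and $p_i-2$. With $p_0=\min\{2,p_1\}$, two integrations give
$$(p_0-1)\phi_i'\le s\phi_i''\le(q-1)\phi_i',\qquad p_0\phi_i\le s\phi_i'\le q\phi_i\qquad(s\ge0).$$
Since $\phi_i''(1)=p_i-1$, it follows that $cs\le\phi_i(s)\le Cs^q$ for $s\ge1$. Therefore $f=1+F_\eps(\xi)$, $X^i=\phi_i'(\xi_i)$ and $a_i=\phi_i''(\xi_i)$ satisfy, uniformly in $\eps$,
\begin{equation}\label{structure}
\sum_i\frac{(X^i)^2}{a_i}\le Cf,\qquad |X|\le Cf^{1-1/q},\qquad|\xi|\le Cf,\qquad X\cdot\xi\ge f-1.
\end{equation}

\begin{lem}\label{approx}
Let $u$ be a solution in $Q_2$ with $|u|\le1$. Then $u$ is the limit in $L^2(Q_1)$ of functions $v\in C^\infty(Q_1)$, each of which satisfies, for some $\eps\in(0,1]$,
\begin{equation}\label{regeq}
v_t=\di\A_\eps(\nabla v),\qquad|v|\le1\qquad\text{in }Q_1.
\end{equation}
\end{lem}

\begin{proof}
Let $g$ and $Y$ be the convolutions of $u$ and $\A(\nabla u)$ with the same non-negative space-time mollifier. Then $g_t=\di Y$ and $|g|\le1$ on $\overline{Q_1}$.

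The field $\A_\eps$ is smooth, with bounded and uniformly positive derivative. By the classical theory \cite{Li,LSU}, the equation in \eqref{regeq} has a weak solution $v$ with $v-g\in L^2(-1,1;H_0^1(K_1))$ and $v=g$ at $t=-1$. This solution is smooth in $Q_1$, and $|v|\le1$ by the maximum principle. By convexity and the Fenchel inequality,
\begin{align*}
\frac12\frac d{dt}\int_{K_1}(v-g)^2&=\int_{K_1}\big(Y-\A_\eps(\nabla v)\big)\cdot\nabla(v-g)\\
&\le\int_{K_1}\big(F_\eps(\nabla g)+F_\eps^*(Y)-Y\cdot\nabla g\big).
\end{align*}
The last integrand is non-negative. Let first $\eps$ and then the mollification radius tend to zero. Its integral over $Q_1$ tends to that of $F(\nabla u)+F^*(\A(\nabla u))-\A(\nabla u)\cdot\nabla u=0$. The lemma follows.
\end{proof}

\section{Proof of Main Theorem}

The first three subsections establish a gradient bound for bounded solutions, with no restriction on the exponents. In them $v$ is a smooth solution of \eqref{regeq}, the quantities $f$, $X$, $a_i$ are evaluated at $\xi=\nabla v$, and integrals are over space-time. Thus $\di X=v_t$. We then prove the expansion of positivity and deduce Theorems \ref{thm1} and \ref{thm2}.

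\subsection{Integral inequality}

The linearized operator is $\mathcal L\psi=\sum_i\partial_i(a_i\partial_i\psi)$.

\begin{lem}\label{bochner}
We have
$$a_i\partial_if=X\cdot\nabla X^i,\qquad\mathcal Lf-f_t\ge\frac{v_t^2}n,\qquad(X\cdot\nabla f)^2\le Cf\sum_ia_i(\partial_if)^2.$$
\end{lem}

\begin{proof}
The identity follows from $\partial_if=\sum_jX^j\partial_{ij}v$ and $\partial_jX^i=a_i\partial_{ij}v$. Taking its divergence gives
$$\mathcal Lf=\sum_{i,j}\partial_iX^j\,\partial_jX^i+X\cdot\nabla v_t=\sum_{i,j}a_ia_j(\partial_{ij}v)^2+f_t.$$
The diagonal terms sum to at least $(\sum_ia_i\partial_{ii}v)^2/n=v_t^2/n$. The last assertion follows from the Cauchy--Schwarz inequality and \eqref{structure}.
\end{proof}

\begin{lem}\label{integral}
Let $\beta\ge4$ and $d>0$. Let $\zeta\in C_c^\infty(Q_1)$ satisfy $0\le\zeta\le1$ and $|\nabla\zeta|^2+|\nabla^2\zeta|+|\zeta_t|\le d^{-2}$. Put
$$\varphi=\zeta^{q\beta}f^{\beta-1},\qquad I=\int(\zeta^qf)^\beta.$$
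Then
\begin{equation}\label{key}
\int|\di(\varphi X)|\le C\beta^2d^{-1}I^{1-\frac1{q\beta}},\qquad\int\zeta^{q\beta}v_t^2\le C\beta^3d^{-2}I^{1-\frac2{q\beta}}.
\end{equation}
\end{lem}

\begin{proof}
Let $\eta=\zeta^{q\beta/2}$ and $m=\beta-2$. Testing the differential inequality of Lemma \ref{bochner} with $f^m\eta^2$ gives
\begin{multline*}
m\int f^{m-1}\eta^2\sum_ia_i(\partial_if)^2+\frac1n\int f^mv_t^2\eta^2\\
\le\frac1{m+1}\int f^{m+1}(\eta^2)_t-\sum_i\int f^m(X\cdot\nabla X^i)\,\partial_i\eta^2.
\end{multline*}
We integrate by parts once more, so that no $a_i$ remains on the right:
\begin{multline*}
-\sum_i\int f^m(X\cdot\nabla X^i)\,\partial_i\eta^2\\
=\int\big(f^mv_t+mf^{m-1}X\cdot\nabla f\big)\,X\cdot\nabla\eta^2+\int f^m\,\nabla^2(\eta^2)(X,X).
\end{multline*}
Note that $f+|X|^2\le Cf^{2-2/q}$, because $q\ge2$. The last assertion of Lemma \ref{bochner} and Young's inequality now give
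\begin{equation}\label{cacc}
\int\big(mf^{m-2}(X\cdot\nabla f)^2+f^mv_t^2\big)\eta^2\le CmJ,
\end{equation}
where $J=\int f^{\beta-2/q}(|\nabla\eta|^2+\eta|\nabla^2\eta|+\eta|\eta_t|)$. By the choice of $\eta$ and H\"older's inequality,
$$J\le C\beta^2d^{-2}\int(\zeta^qf)^{\beta-2/q}\le C\beta^2d^{-2}I^{1-\frac2{q\beta}}.$$
Since $f\ge1$, this proves the second estimate. For the first, write
$$\di(\varphi X)=f^{\beta/2}\eta\,\Big[(\beta-1)f^{\frac m2-1}\eta\,X\cdot\nabla f+f^{\frac m2}\eta\,v_t+2f^{\frac m2}X\cdot\nabla\eta\Big].$$
The factor $f^{\beta/2}\eta$ has $L^2$ norm $I^{1/2}$. By \eqref{cacc} and \eqref{structure}, the bracket has $L^2$ norm at most $C\beta J^{1/2}$.
\end{proof}

\subsection{\texorpdfstring{$L^\beta$}{L-beta} bound of the gradient in \texorpdfstring{$Q_{3/4}$}{a smaller cube}}

\begin{lem}\label{lbeta}
For every $\beta\ge4$ we have $\|f\|_{L^\beta(Q_{3/4})}\le C(\beta)$. Moreover $\|v_t\|_{L^2(Q_{3/4})}\le C$, and
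\begin{equation}\label{holder}
|v(z)-v(z')|\le C|z-z'|^{1/4}\qquad\text{for }z,z'\in Q_{5/8}.
\end{equation}
\end{lem}

\begin{proof}
Fix $\zeta$ equal to $1$ on $Q_{3/4}$. Using $f\le X\cdot\nabla v+1$, $|v|\le1$ and \eqref{key}, we get
$$I=\int\varphi f\le-\int v\,\di(\varphi X)+\int\varphi\le C\beta^2I^{1-\frac1{q\beta}}+CI^{1-\frac1\beta}.$$
Hence $I\le C(\beta)$. The bound for $v_t$ then follows from \eqref{key}.

For \eqref{holder}, take $\rho\in C_c^\infty(Q_1)$ with $\int\rho=1$. For $0<r\le1/8$ put $\rho_r(x,t)=r^{-n-2}\rho(x/r,t/r^2)$ and $v^r=v*\rho_r$. Since $r\partial_r\rho_r=-\di(x\rho_r)-2\partial_t(t\rho_r)$, the equation gives
$$r\partial_rv^r=-\sum_i\big(\partial_iv*(x_i\rho_r)+2X^i*(t\,\partial_i\rho_r)\big),\qquad\partial_tv^r=\sum_iX^i*\partial_i\rho_r.$$
We have $|\nabla v|+|X|\le Cf$. H\"older's inequality with $\beta=2n+4$ therefore yields
$$|\partial_rv^r|+|\nabla v^r|+r|\partial_tv^r|\le Cr^{-1/2}\qquad\text{in }Q_{5/8}.$$
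In particular $|v-v^r|\le Cr^{1/2}$. If $|z-z'|\le1/64$, the choice $r=|z-z'|^{1/2}$ gives \eqref{holder}. Otherwise it follows from $|v|\le1$.
\end{proof}

\subsection{Moser iteration}

\begin{prop}\label{reg}
Let $u$ be a solution of \eqref{eq} in $Q_{2r}$ with $|u|\le M$. Then $u$ has a continuous representative, and
$$\|\nabla u\|_{L^\infty(Q_r)}+\|u_t\|_{L^2(Q_r)}+[u]_{C^{1/4}(Q_r)}\le C(M,r).$$
\end{prop}

\begin{proof}
By \eqref{scale} and a covering argument, it suffices to bound these norms on $Q_{1/2}$ when $|u|\le1$ in $Q_2$. By Lemmas \ref{approx} and \ref{lbeta}, it remains to show that $f\le C$ in $Q_{1/2}$ for solutions of \eqref{regeq}.

Let $\frac12\le r'<r''\le\frac58$ and $\delta=r''-r'$. Choose $\zeta$ as in Lemma \ref{integral}, equal to $1$ on $Q_{r'}$ and supported in $Q_{r'+\delta/2}$, with $d=c\delta$. Note that $I\ge|Q_{1/2}|=1$. Let $0<\ell\le\delta/2$ and $h\in Q_\ell$. Convexity of $F_\eps$ gives
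$$f-f(\cdot+h)\le X\cdot\nabla\big(v-v(\cdot+h)\big).$$
Multiply by $\varphi$, integrate by parts, and use \eqref{holder} and \eqref{key}:
$$\int\varphi\,\big(f-f(\cdot+h)\big)\le C\ell^{1/4}\beta^2\delta^{-1}I.$$
Let $g(z)$ be the mean of $f$ over $z+Q_\ell$. Averaging in $h$ and using $f^\beta-g^\beta\le\beta f^{\beta-1}(f-g)$, we obtain
$$I\le\int\zeta^{q\beta}g^\beta+C\ell^{1/4}\beta^3\delta^{-1}I.$$
Take $\ell=c(\delta/\beta^3)^4$, so that the last term is at most $I/2$. By Jensen's inequality,
$$\sup_{\operatorname{supp}\zeta}g^{\beta/2}\le\ell^{-n-1}\int_{Q_{r''}}f^{\beta/2},\qquad\int_{\operatorname{supp}\zeta}g^{\beta/2}\le\int_{Q_{r''}}f^{\beta/2}.$$
Therefore
$$\int_{Q_{r'}}f^\beta\le C\Big(\frac{\beta^3}\delta\Big)^{4n+4}\Big(\int_{Q_{r''}}f^{\beta/2}\Big)^2.$$
With $r_j=\frac12+2^{-j-1}$ and $\beta=2^{j+1}$, this reads
$$\|f\|_{L^{2^{j+1}}(Q_{r_{j+1}})}\le C^{j2^{-j}}\|f\|_{L^{2^j}(Q_{r_j})}\qquad(j\ge2).$$
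Iterating and using Lemma \ref{lbeta}, we get $\sup_{Q_{1/2}}f\le C\|f\|_{L^4(Q_{5/8})}\le C$.
\end{proof}

\begin{cor}\label{tools}
\begin{enumerate}
\item[(i)] For every $\Lambda\ge1$ there is $\sigma(\Lambda)\in(0,1)$ with the following property. If $u$ is a solution in $z+Q[k,R]$ with $0\le u\le\Lambda k$ and $u(z)\ge k$, then $u>k/2$ on the closure of $z+Q[k/2,\sigma(\Lambda)R]$.
\item[(ii)] A locally uniformly bounded sequence of solutions has a subsequence converging locally uniformly to a solution.
\end{enumerate}
\end{cor}

\begin{proof}
For (i), scale to $k=R=1$ and use the H\"older bound.

For (ii), pass to a subsequence with $u_j\to u$ locally uniformly and $\nabla u_j\to\nabla u$ weakly-$*$ in $L^\infty_{loc}$. Test the equation for $u_j$ with $\eta(u_j-u)$, where $\eta\ge0$ is a cut-off function. Since $\partial_tu_j$ is bounded in $L^2_{loc}$, we find
$$\int\eta\,\big(\A(\nabla u_j)-\A(\nabla u)\big)\cdot\nabla(u_j-u)\to0.$$
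By strict monotonicity of $\A$, the gradients converge locally in measure. So we can pass to the limit in the equation.
\end{proof}

\subsection{Expansion of positivity}

We first build a comparison function, for arbitrary exponents. For $L\ge2$ let $V_L$ be the space of $\psi\in L^2(\R^n)$ that vanish outside $K_L$ and have $\partial_i\psi\in L^{p_i}(\R^n)$ for all $i$. The functional equal to $\int F(\nabla\psi)$ on $V_L$ and to $+\infty$ elsewhere is convex, lower semicontinuous and densely defined on $L^2(K_L)$.

By \cite[Chapter III]{Br}, it has a gradient flow $w_L\in C([0,\infty);L^2)$ with $w_L(0)=\chi_{K_1}$. The flow is locally Lipschitz from $(0,\infty)$ to $L^2$. For a.e. $t>0$ it satisfies $w_L(t)\in V_L$ and
\begin{equation}\label{flow}
\int_{\R^n}\big(\partial_tw_L\,\psi+\A(\nabla w_L)\cdot\nabla\psi\big)\,dx=0\qquad\text{for all }\psi\in V_L.
\end{equation}
The choice $\psi=w_L$ shows that $\partial_iw_L\in L^{p_i}(\R^n\times(0,\infty))$. The choices $(w_L-1)_+$, $(-w_L)_+$, and $\min\{w_L/\eps,1\}$ with $\eps\to0$, show that
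\begin{equation}\label{wbounds}
0\le w_L\le1,\qquad\int_{\R^n}w_L(x,t)\,dx\le2^n.
\end{equation}
Extend $w_L$ by zero to $t<0$. Then, in distributions,
\begin{equation}\label{source}
\partial_tw_L-\di\A(\nabla w_L)=\chi_{K_1}(x)\,\delta_0(t)\qquad\text{in }K_L\times\R.
\end{equation}
So $w_L$ is a solution, and is continuous, in $(K_L\times\R)\setminus Z$, where $Z=\overline{K_1}\times\{0\}$.

\begin{lem}\label{barrier}
\begin{enumerate}
\item[(i)] If $u\ge0$ is a solution near $\overline{K_L}\times[0,T]$ and $u(\cdot,0)\ge1$ on $K_1$, then $u\ge w_L$ in $K_L\times(0,T]$. Also $w_L\le w_{L'}$ for $L\le L'$.
\item[(ii)] If $t>0$, $x\in K_L$ and $|y_i|\le|x_i|$ for all $i$, then $w_L(y,t)\ge w_L(x,t)$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) For a.e. $t$, the function $\psi=(w_L-u)_+$ belongs to $V_L$. It is also an admissible test function for $u$, by Proposition \ref{reg}. Subtracting the two equations and using the monotonicity of $\A$ gives $\frac d{dt}\int\psi^2dx\le0$. Since $\psi=0$ at $t=0$, we get $\psi\equiv0$. The same proof applies with $w_{L'}$ in place of $u$.

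(ii) Let $H=\{\pm x_i>a\}$ with $a\ge0$, and let $\iota$ be the reflection in $\partial H$. Then $\iota(K_r\cap H)\subset K_r$ for every $r$. Put $\psi=(w_L-w_L\circ\iota)_+\chi_H$. Both $\psi$ and $\psi\circ\iota$ belong to $V_L$, and $\psi=0$ at $t=0$. Test \eqref{flow} with $\psi-\psi\circ\iota$ and change variables. Since $F$ is even in $\xi_i$, we again get $\frac d{dt}\int\psi^2dx\le0$. Hence $w_L\le w_L\circ\iota$ in $H$. Varying $H$ proves (ii).
\end{proof}

By Corollary \ref{tools}(ii), the increasing limit
\begin{equation}\label{w}
w=\lim_{L\to\infty}w_L
\end{equation}
is a solution in $\R^{n+1}\setminus Z$. It satisfies \eqref{wbounds} and the monotonicity in Lemma \ref{barrier}(ii).

\begin{lem}\label{expansion}
Assume \eqref{range}. There are $\mu\in(0,\frac12]$, $T>0$ and $L\ge2$, depending only on $n$ and the $p_i$, with the following property. If $u\ge0$ is a solution near $\overline{K_L}\times[0,T]$ and $u(\cdot,0)\ge1$ on $K_1$, then $u(\cdot,T)\ge\mu$ on $K[\mu,2]$.
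\end{lem}

\begin{proof}
It suffices to find $\mu\in(0,\frac12]$ and $T>0$ such that
\begin{equation}\label{goal}
w(\cdot,T)>\mu\quad\text{on some translate of }\overline{K[\mu,2]}.
\end{equation}
Indeed, let $y$ be a vertex of $K[\mu,2]$. The translate has a vertex $x$ with $|x_i|\ge|y_i|$ for all $i$, so $w(y,T)>\mu$. Then $w_L(y,T)>\mu$ for some large $L$, and Lemma \ref{barrier} gives the conclusion.

Suppose that \eqref{goal} never holds, and put $R_0=2/\sigma(2)$. Let $z\notin Z$ with $w(z)>0$. By Corollary \ref{tools}(i), the cylinder $z+Q[w(z),R_0]$ either meets $Z$ or contains a point where $w>2w(z)$.

Fix $j\ge1$ and $k=2^{-j}$. Start at a point $z$ with $w(z)\ge k$, and keep moving to a point with more than twice the value until the cylinder meets $Z$. Since $w\le1$, there are at most $j-1$ moves. Each cylinder involved is contained in the concentric translate of $Q[k,R_0]$. Thus
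$$z\in Z+j\,Q[k,R_0]\subset(j+1)\,Q[k,R_0].$$
With $R=(j+1)^qR_0$ and $Q=Q[k,R]$, we conclude that
$$Z\subset Q\qquad\text{and}\qquad w<k\ \text{ outside }Q.$$

Let $\rho_i$ and $\tau$ be the half-sides of $Q$, so that $\rho_i^{p_i}=\tau k^{p_i-2}$. Take $L$ with $4Q\subset K_L\times\R$. For $z\in3Q\setminus2Q$, the cylinder $z+Q$ is disjoint from $Q$, so $0\le w_L\le k$ on it. Proposition \ref{reg} and \eqref{scale} give
$$|\partial_iw_L|\le Ck/\rho_i\qquad\text{a.e. in }3Q\setminus2Q.$$
Choose $\psi\in C_c^\infty(3Q)$ with $\psi=1$ on $2Q$, $|\psi_t|\le C/\tau$ and $|\partial_i\psi|\le C/\rho_i$. By \eqref{source} and \eqref{mass},
\begin{align*}
2^n&=\int\big(-w_L\psi_t+\A(\nabla w_L)\cdot\nabla\psi\big)\le C|Q|\Big(\frac k\tau+\sum_i\frac{k^{p_i-1}}{\rho_i^{p_i}}\Big)\\
&\le Ck\,\big|K[k,R]\big|\le C(j+1)^{q\Theta}\,2^{-j(n+1-q\Theta)}.
\end{align*}
By \eqref{range} the right side tends to zero as $j\to\infty$. This is a contradiction.
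\end{proof}

\subsection{Proof of Theorem \ref{thm1}}

Let $\mu,T$ be as in Lemma \ref{expansion}. Put $\sigma=\sigma(1/\mu)$ and $L_0=\sum_{j\ge0}2^{-j/q}$. Suppose first that $u\ge0$ is a solution in $Q_N$ with $u(0,0)\ge1$, where $N>L_0$ is fixed below.

\emph{Step 1: selection of a point.} Let $P_j=Q[\mu^{-j},2^{-j}]$, which lies in $2^{-j/q}Q_1$, and let $z^0=0$. Given $z^j$ with $u(z^j)\ge\mu^{-j}$, choose $z^{j+1}\in z^j+P_j$ with $u(z^{j+1})\ge\mu^{-j-1}$, if there is such a point. All the sets $z^j+P_j$ lie in $Q_{L_0}$, where $u$ is bounded. So the process stops at some $z^j=(x_*,t_*)$, and $u\le\mu^{-j-1}$ in $z^j+P_j$.

Put $k_l=\mu^l/2$ for $l\in\mathbb Z$. By Corollary \ref{tools}(i), for every $\kappa\in(0,\sigma]$,
$$u(\cdot,t_*)\ge k_{-j}\qquad\text{on }x_*+K[k_{-j},2^{-j}\kappa].$$

\emph{Step 2: iteration.} Put $\tau_l=2^lk_l^{2-q}$, so that $\tau_{l+1}\ge2\tau_l$. Suppose that $u\ge k_l$ on $x_*+K[k_l,2^l\kappa]$ at some time. By Lemma \ref{expansion} and \eqref{scale}, the same statement holds for $l+1$ after a further time $\kappa T\tau_l$. Applying this for $l=-j,\dots,m$, where $m\ge0$, gives
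\begin{equation}\label{spread}
u(\cdot,t_*+\kappa S)\ge k_{m+1}\quad\text{on }x_*+K[k_{m+1},2^{m+1}\kappa],\qquad S=T\sum_{l=-j}^m\tau_l.
\end{equation}
Here $T\tau_m\le S\le2T\tau_m$. Fix $m$, independently of $u$, so large that
$$T_0:=\sigma T\tau_m/4\ge4L_0,\qquad K[1,2^{m+1}\sigma/32]\supset K_{L_0+1}.$$
The boxes above increase with $l$, and the total time is at most $2T\tau_m$. Hence all the cylinders used lie in a compact set independent of $j$, $\kappa$ and $u$. We choose $N$ so that $Q_N$ contains this set.

If $t\in[T_0/2,2T_0]$, then $\kappa=(t-t_*)/S$ belongs to $[\sigma/32,\sigma]$. So \eqref{spread} yields
$$u\ge k_{m+1}\qquad\text{on }K_1\times[T_0/2,2T_0].$$
Applied to $k^{-1}u(z_0+D_{k,\tau/T_0}\,\cdot)$, this proves (a) with some constant $C_1>1$.

\emph{Step 3: the upper bound.} By scaling let $z_0=0$ and $k=\tau=1$, so that $u(0,0)\le1$. Put $M=2C_1$. Let $y\in K(M,1/C_1)$ and $s\in[\frac12,2]$. For $C$ large, $Q(1,C)$ contains all the cylinders $(y,-s)+Q(M,C_1)$. If $u(y,-s)\ge M$, then (a), applied at $(y,-s)$ with parameters $(M,1)$, gives $u(0,0)\ge2$. Hence $u(y,-s)<M$. Enlarging $C$ so that $C\ge M$ and $K(1,1/C)\subset K(M,1/C_1)$, we obtain (b). \qed

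\subsection{Proof of Theorem \ref{thm2}}

Here $q=2$ and \eqref{range} holds.

\emph{Step 1: a barrier.} We claim that if $u$ is a solution near $\overline{K_1}\times[0,1]$ with $u(\cdot,0)\le2$ on $K_1$, then $u(0,1)\le C_0$ for a constant $C_0$. For $|y|<1$ let
$$g_i(y)=\big(1-|y|^{\frac{p_i}{p_i-1}}\big)^{-\frac{p_i}{2-p_i}}.$$
Then $|g_i'|^{p_i-2}g_i'$ is a constant multiple of $y\,(1-|y|^{p_i/(p_i-1)})^{-2(p_i-1)/(2-p_i)}$, and so $(|g_i'|^{p_i-2}g_i')'\le Cg_i$. Since $p_i-1<1$, the function
$$b(x,t)=B\sum_i(1+t)^{\frac1{2-p_i}}g_i(x_i)$$
satisfies $b_t\ge\di\A(\nabla b)$ for a large constant $B\ge2$. It is at least $2$ and tends to infinity at $\partial K_1$. Testing with $(u-b)_+$ gives $u\le b$, which proves the claim.

\emph{Step 2: a lower bound without waiting time.} Let $u\ge0$ be a solution in $Q_N$, where $N$ is a sufficiently large constant, and let $u(0,0)\ge1$. Put $x^0=0$. As long as possible, choose $x^{j+1}\in x^j+K(2^j,1)$ with $u(x^{j+1},0)\ge2^{j+1}$. The half-sides $2^{-j(2-p_i)/p_i}$ are summable. Hence the points stay in a fixed cube $K_{L_1}$, and the process stops at some $j$. The solution
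$$\tilde u(z)=2^{-j}u\big((x^j,0)+D_{2^j,1}z\big)$$
is defined in $Q_{N-L_1}$. It satisfies $\tilde u(0,0)\ge1$ and $\tilde u(\cdot,0)\le2$ on $K_1$.

By Step 1, $\tilde u(0,1)\le C_0$. Theorem \ref{thm1}(b), applied at $(0,1)$ with parameters $(C_0,1)$, bounds $\tilde u$ by a constant in a fixed neighbourhood of the origin. By Proposition \ref{reg} there is a constant $s\in(0,1)$ with $\tilde u(0,-s)\ge\frac12$. Thus $u(x^j,-s)\ge\frac12$.

Let $C$ be the constant of Theorem \ref{thm1}. Since every $p_i<2$, there is a constant $k\in(0,\frac12]$ with $K(k,s/C)\supset K_{L_1+1}$. Theorem \ref{thm1}(a), applied at $(x^j,-s)$ with parameters $(k,s)$, gives $u\ge k/C$ on $K_1\times[-s/2,s]$. So, for a constant $c_1\in(0,1)$,
\begin{equation}\label{ell}
u\ge c_1\quad\text{in }Q_{c_1}.
\end{equation}

\emph{Step 3: conclusion.} Now let $u\ge0$ be a solution in $Q_{N+1}$ with $u(0,0)\le1$, and put $M=2/c_1$. If $u(z)\ge M$ at some $z\in D_{M,1}Q_{c_1}$, then \eqref{ell}, rescaled about $z$, gives $u(0,0)\ge2$. So $u\le M$ in $D_{M,1}Q_{c_1}$. Together with \eqref{ell} and scaling, this proves the last assertion of the theorem.

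By Proposition \ref{reg}, we also have $|\nabla u|\le C$ near the origin. After scaling, there is a constant $C_2$ with the following property: if $u(z_0)\le k$ and $z_0+Q(k,C_2\tau)\subset P$, then $\sum_i|\partial_iu|^{p_i}\le Ck^2/\tau$ near $z_0$. Let $z_0\in\frac12P$ be a point where $\nabla u$ exists, and let $k>u(z_0)$. Define $\tau$ by
$$\frac1{C_2\tau}=\frac2T+\sum_i\frac{2^{p_i}k^{p_i-2}}{R_i^{p_i}}.$$
Then the required inclusion holds, and letting $k\downarrow u(z_0)$ gives \eqref{cy}. \qed

\section{Global solutions and sharpness}

The solutions in Theorem \ref{thm3} are limits of rescalings of the function $w$ in \eqref{w}. We rescale along a coordinate in which the width of $Q[k,R]$ does not depend on $k$.

\subsection{Proof of Theorem \ref{thm3}}

Assume $q\Theta\ge n+1$. Define a coordinate $s$ on $\R^{n+1}$ and numbers $s_0,b$ by
$$(s,s_0,b)=(x_n,1,1/q)\quad\text{if }p_n\ge2,\qquad(s,s_0,b)=(t,0,1)\quad\text{if }p_n<2.$$
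In both cases $w$ is a solution in $\{s>s_0\}$, and the half-side of $Q[k,R]$ in the direction $s$ is $R^b$. Put
$$h(y)=\sup_{\{s\ge y\}}w\qquad(y>s_0).$$
By Proposition \ref{reg}, $w$ is uniformly continuous on each of these half-spaces. So $h$ is continuous and non-increasing.

\emph{Step 1: $h(y_0)>0$ for some $y_0>s_0$.} If $s=t$, this follows from $w\ge w_L$ and $w_L(t)\to\chi_{K_1}$ as $t\downarrow0$. Let $s=x_n$, and suppose that $h\equiv0$. By symmetry, $w_3$ then vanishes for $|x_n|>1$. Consider
$$\tilde w(x,t)=w_3(x,t)+w_3(x-2e_n,t)+\chi_{\{t<0\}}\qquad\text{in }(e_n+K_1)\times\R.$$
The first two terms have essentially disjoint supports, so their fluxes add. By \eqref{source}, their sources add up to $\delta_0(t)$, which cancels the time derivative of the third term. Hence $\tilde w$ is a bounded solution, and it is continuous by Proposition \ref{reg}. But $\tilde w(e_n,t)$ equals $1$ for $t<0$ and $0$ for $t>0$, a contradiction.

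\emph{Step 2: decay of $h$.} Let $\Lambda=2/\delta$. We claim that
\begin{equation}\label{decay}
h(y+d)\ge h(y)/\Lambda>0\quad\Longrightarrow\quad d\le\sigma(2\Lambda)^{-b}.
\end{equation}
Let $d>0$, and put $k=h(y)/(2\Lambda)$, $R=d^{1/b}$ and $\sigma=\sigma(2\Lambda)$. Choose $z=(x,t)$ with $s(z)\ge y+d$ and $w(z)\ge k$. Then $z+Q[k,R]\subset\{s>y\}$, so $w\le2\Lambda k$ on this cylinder. Corollary \ref{tools}(i), \eqref{wbounds} and \eqref{mass} give
$$2^n\ge\int_{\R^n}w(\cdot,t)\ge2^n(\sigma R)^\Theta(k/2)^{n+1-q\Theta}\ge2^n(\sigma R)^\Theta.$$
The last step uses $k\le1$ and $q\Theta\ge n+1$. Thus $R\le1/\sigma$, which is \eqref{decay}.

It follows that $h(y)\to0$ as $y\to\infty$. So there are $y_0<y_1<\cdots$ with $h(y_j)=\Lambda^{-j}h(y_0)$. By \eqref{decay}, the gaps $d_j=y_{j+1}-y_j$ are bounded.

\emph{Step 3: rescaling.} There are $\gamma>0$ and an infinite set $\mathcal J$ of indices such that
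\begin{equation}\label{gaps}
d_i\ge\gamma d_j\qquad\text{for all }j\in\mathcal J\text{ and }i\le j.
\end{equation}
Indeed, if $\inf d_j>0$, boundedness of the gaps lets us take all indices. Otherwise take $\gamma=1$ and the indices with $d_j=\min_{i\le j}d_i$.

For $j\in\mathcal J$ choose $z_j$ with $s(z_j)\ge y_j$ and $k_j:=w(z_j)\ge h(y_j)/2$. Put
$$u_j(z)=k_j^{-1}w(z_j+D_{k_j,\tau_j}z),\qquad\tau_j=d_j^{1/b}k_j^{2-q}.$$
The map $D_{k_j,\tau_j}$ multiplies the coordinate $s$ by $d_j$. By \eqref{gaps}, we have $y_j-\gamma md_j\ge y_{j-m}$ for integers $0\le m\le j$. Therefore $u_j$ is a solution in $\{s>-\gamma j\}$, and
$$u_j(0,0)=1,\qquad0\le u_j\le2\Lambda^m\ \text{ on }\{s\ge-\gamma m\},\qquad u_j\le\frac2\Lambda=\delta\ \text{ on }\{s\ge1\}.$$
By Corollary \ref{tools}(ii) and a diagonal argument, a subsequence converges locally uniformly in $\R^{n+1}$ to a solution with the required properties. \qed

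\subsection{Proof of Corollary \ref{cor}}

If $p_n<2$ and $\bar p>\frac{2n}{n+1}$, then \eqref{cy} holds by Theorem \ref{thm2}. Whenever \eqref{cy} holds, letting $R_i,T\to\infty$ shows that a global non-negative solution has $\nabla u=0$. The equation then gives $u_t=0$, so $u$ is constant.

In every other case there is a non-constant global non-negative solution. For $p_n=2$ take $e^{x_n+t}$. For $p_n>2$ take
$$u=\Big(\frac{p_n-2}{p_n-1}\,(x_n+t)_+\Big)^{\frac{p_n-1}{p_n-2}}.$$
For $p_n<2$ and $\bar p\le\frac{2n}{n+1}$, use Theorem \ref{thm3}. \qed

\medskip
We close with a question. For the doubly nonlinear equation $\partial_t(u^\alpha)=\di\A(\nabla u)$ with $\alpha>0$, the analogue of \eqref{mass} suggests the condition $\max\{1+\alpha,p_n\}\,\Theta<n+\alpha$. Is this the exact range of the intrinsic Harnack inequality when $\alpha\ne1$?

\end{document}
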